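\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{propo}{Proposition}[section]
\newtheorem{lemma}[propo]{Lemma}
\newtheorem{definition}[propo]{Definition}
\newtheorem{coro}[propo]{Corollary}
\newtheorem{thm}[propo]{Theorem}

\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\prob{{\mathbb P}}
\def\G{{\mathbb G}}
\def\bX{{\mathbf X}}
\def\cL{{\cal L}}
\def\sT{{\sf T}}
\def\normal{{\sf N}}
\def\de{{\rm d}}
\def\eps{\varepsilon}
\def\htheta{\widehat{\theta}}
\def\one{{\mathbf 1}}
\def\<{\langle}
\def\>{\rangle}

\title{High Dimensional Robust Regression:\\ Arbitrary Designs via Random Deletion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Donoho and Montanari characterized convex M-estimators for Gaussian designs
when the number of parameters $p$ is proportional to the sample size $n$.
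For other designs, a bounded number of outliers can defeat every such estimator,
and the non-convex alternatives are NP-hard even to approximate.

We show that robust regression is nevertheless possible in polynomial time
for \emph{every} design, once the values of the outliers contain some randomness.
Their positions, covariates and magnitudes can be adversarial.
With two or more responses, rows in general position and noiseless inliers,
we correct a constant fraction of outliers for every ratio $n/p>1$.
For centered Gaussian outliers this fraction tends to one as $n/p$ grows.
With one response, we correct $cn/(\log n)^{10}$ outliers, and we obtain error
of order $\sqrt{p/n}$ at most design points under symmetric unimodal noise with a
moment of any positive order. No incoherence or conditioning constant enters these guarantees.

The algorithms balance the leverages and delete observations at random according
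to their residuals. The analysis shows that the deletions cannot reveal much about
an outlier without removing it.
\end{abstract}

\section{Robust regression under arbitrary designs}

We observe
\begin{equation}\label{eq:model}
Y=\bX\theta_0+W,
\end{equation}
where $\bX\in\R^{n\times p}$ is a known design of rank $p$, with rows $X_i$, and
$\theta_0\in\R^{p\times q}$ is unknown. The responses $Y_i$ and errors $W_i$ lie in
$\R^q$. Ordinary regression has $q=1$, and multivariate regression has $q\ge2$.
We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the Frobenius norm, and
$\delta=n/p$. The design is in \emph{general position} if any $p$ of its rows are
linearly independent.

Huber \cite{Hub73} proposed to guard against large errors by minimizing a convex
loss of the residuals. For Gaussian designs and fixed $\delta$, the error of this
estimator was predicted in \cite{EK13} and derived rigorously by Donoho and
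Montanari \cite{DM16}. They list non-Gaussian designs as the hardest of their open
directions. Universality results have since covered other random designs
\cite{EK18,HS23}, and non-convex losses have been analyzed for Gaussian and
rotationally invariant ones \cite{MS26,LAP26}.

A statistician, however, is usually handed the design. It can have leverage points,
nearly repeated rows, or directions that are determined by a few observations.
We ask whether any computable estimator is robust for all designs when $p$ is
proportional to $n$.

\subsection{Robustness without assumptions on the design}

There are two reasons to expect a negative answer. First, for some designs,
$\delta$ outliers defeat every convex M-estimator, even with weights adapted to
$\bX$ (Proposition \ref{pr:convex}). Second, consider the truncated loss
\begin{equation}\label{eq:loss}
\cL_\sigma(\theta)=\sum_{i=1}^n\min\Big\{1,\frac{|Y_i-X_i\theta|^2}{\sigma^2}\Big\},
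\qquad \cL_0(\theta)=\#\{i:Y_i\ne X_i\theta\}.
\end{equation}
Given that $\min\cL_0\le\eps n$, it is NP-hard to find $\theta$ with
$\cL_0(\theta)\le(1-\eps)n$ \cite{GR09}.

Both obstacles can be overcome when the large errors have densities. Suppose, for
example, that the $W_i$ are independent, each with a spherically symmetric unimodal
law, on arbitrary unknown scales. For $q\ge2$, our main theorem gives a polynomial
time estimator such that, for all $n$, $p$, $\bX$ and $\sigma$,
\begin{equation}\label{eq:headline}
\E\,\cL_\sigma(\htheta)\le\eps n+C(\eps)\,\E\,\cL_\sigma(\theta_0).
\end{equation}
For $q=1$, an error larger than $\sigma$ is charged $(|W_i|/\sigma)^\alpha$ instead
of $1$ on the right, with $\alpha>0$ as small as we please.

Our conclusions are as follows. The first two concern designs in general position
and inliers without noise.
\begin{enumerate}
\item For $q\ge2$ and every $\delta>1$, we recover $\theta_0$ with probability $0.99$
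in the presence of $c(\delta)n$ outliers. An adversary can choose the design, the
positions of the outliers and their values, provided each value is then perturbed by
Gaussian noise of relative size one percent. For $q=1$ we tolerate
$c(\delta)n/(\log n)^{10}$ outliers (Corollary \ref{co:exact}).
\item For $q\ge2$ and centered Gaussian outliers with arbitrary variances, a fraction
$C\delta^{-1/8}$ of inliers is enough (Theorem \ref{th:most}).
\item For $q=1$ and Cauchy, Student or symmetric stable noise, there are polynomial
time fitted values with error $O(\sqrt{p/n})$ at $99\%$ of the design points,
uniformly over all designs (Corollary \ref{co:tails}).
\end{enumerate}

The closest result we know is due to Chandrasekaran, Meka and Stavropoulos
\cite{CMS25}. They treat the dual problem of sparse regression for arbitrary
matrices and random supports, and need a number of equations of order $k^4$ for
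sparsity $k$. In regression itself, corruptions at random positions were treated in
\cite{DPT21}, with $n$ a large power of $p$, and in \cite{CKMY21}, with bounds on the
norms of the covariates and the parameter. Other results that allow a constant
fraction of outliers assume restricted isometry, spreadness or hypercontractivity
\cite{CT05,DNS21,KKM18}. For arbitrary codes, linear algebra corrects $k$ errors when
there are $q\ge k$ responses \cite{MK90}. Here $q=2$ suffices.

\subsection{Proof strategy: random deletion}

The proof has three steps.
\begin{itemize}
\item We introduce \emph{random deletion} algorithms. They reweight the rows so that
no leverage is too large, fit weighted least squares, and delete rows at a rate
comparable to their squared residuals.
\item We prove a \emph{survival bound} for one outlier, with all the other errors held
fixed. An outlier can survive for long only if the other rows predict its value
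accurately. They can learn this value only through the deletions, and we arrange that
the outlier is deleted faster than they learn.
\item We write the expected number of deletions as a sum over the outliers. The
survival bound controls each term.
\end{itemize}
We never bound the smallest singular value of a submatrix. That quantity can be
arbitrarily small here.

\subsection{Underlying tools}

Downweighting leverage points goes back to the generalized M-estimators of Mallows
and Schweppe. Our weights are a form of Forster's transform \cite{For02}, used in
robust estimation in \cite{HM13,DPT21}. The procedure that lowers them one row at a
time follows \cite{CLM15}. Random removal of high-scoring points is the filtering
method of \cite{DKK19}. The rounding identity in Appendix \ref{app:weights} is a
sequential form of a known identity for determinantal sampling \cite{DKM20}.

Isolating one observation is the leave-one-out method of \cite{EK13}. Bounding an
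adaptive procedure by a R\'enyi divergence \cite{Mir17}, and removing an individual
before it has leaked too much \cite{GLM10,KMS21}, are ideas from differential privacy.

\subsection{The role of the second response}\label{sec:heuristic}

The following heuristic explains the difference between $q=1$ and $q\ge2$. An outlier
falls within relative distance $u$ of a prediction made without it with probability
about $u^q$. Such a coincidence can cause about $1/u$ wrong deletions. The sum of
$u^{q-1}$ over dyadic scales converges exactly when $q\ge2$.

\section{Random deletion algorithms}

\subsection{A family of weighted fits}

A \emph{state} is a vector of weights $\omega\in[0,1]^n$ such that $\Omega^{1/2}\bX$
has rank $p$, where $\Omega={\rm diag}(\omega)$. To \emph{delete} row $i$ is to set
$\omega_i=0$. Let $P$ be the orthogonal projection onto the complement of the column
space of $\Omega^{1/2}\bX$, and put
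\[
r=P\,\Omega^{1/2}Y,\qquad Q=\|r\|^2=\min_\theta\sum_i\omega_i|Y_i-X_i\theta|^2 .
\]
The leverage of row $j$ is $1-P_{jj}$, and $\sum_iP_{ij}^2=P_{jj}\le1$. For
$\omega_j>0$,
\begin{equation}\label{eq:lev}
P_{jj}=\frac1{1+\omega_jg_j},\qquad
g_j=X_j\Big(\sum_{i\ne j}\omega_iX_i^\sT X_i\Big)^{-1}X_j^\sT ,
\end{equation}
with $g_j=\infty$ if the matrix is singular.

Row $j$ is \emph{live} if $\omega_jP_{jj}>0$. Deleting a live row preserves the rank.
A row that is not live has $r_j=0$, and it does not become live when weights are
lowered. Both algorithms start from $\omega=(1,\dots,1)$ and only lower weights, so
$Q$ never increases.

Let $\bX_I$ be the submatrix with rows in $I$, and set
\[
\Delta=\det(\bX^\sT\bX)\big/\min\{\det(\bX_I)^2:\ |I|=p,\ \det\bX_I\ne0\}.
\]
By \emph{polynomial time} we mean an expected number of arithmetic operations and
random draws that is polynomial in $n$, $q$ and a given upper bound on $\log\Delta$.
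For rational $\bX$, Hadamard's inequality gives such a bound that is polynomial in the
length of the input. Only the running time depends on $\Delta$.

\subsection{Single deletion}

This algorithm is for designs in general position and large $\delta$. It has a
parameter $h\in(0,1/2]$ and repeats two steps.
\begin{description}
\item[Balancing.] If fewer than $3p/h$ rows remain, halt and report failure.
Otherwise, while some row has leverage above $h$, halve its weight.
\item[Deletion.] If $Q=0$, output the weighted least squares fit. Otherwise delete
one row, chosen to be $i$ with probability $|r_i|^2/Q$.
\end{description}
Each weight is halved at most $1+\log_2(\Delta/h)$ times (Appendix \ref{app:weights}).

\subsection{Batch deletion}

When $\delta$ is close to one, most leverages are close to one. An outlier then shows
mainly in the residuals of other rows, and deleting those rows reveals its value. We
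prevent this by using a common threshold for all rows, and by also deleting rows that
are correlated with those above the threshold.

Fix $\gamma\in(0,1/5)$ and $\alpha\in(0,1/4]$. Put
\[
a=1/\alpha,\qquad B=10^{12}a^8\gamma^{-4},\qquad s_{ij}=(1-BP_{ij}^2)_+ ,
\]
and choose a positive integer $N\ge(\log\Delta)/(\gamma n)$. Define
\[
y(z)=\min\{(z-1)_+,1\},\qquad \chi(z)=\sin^2\big(\tfrac\pi2y(z)^2\big).
\]
Thus $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. A round has three steps.
\begin{description}
\item[Balancing.] While some live row has $P_{jj}<\gamma$, take the first such row.
Halve its weight if $\omega_j>2^{-N}$, and delete it otherwise. Then stop if $Q=0$.
\item[Firing.] Let $R=\max_i|r_i|$, and draw $\lambda$ with density $2\lambda/R^2$ on
$[0,R]$. Each row \emph{fires} independently with probability $\chi(|r_i|/\lambda)$.
Let $F$ be the set of rows that fire.
\item[Deletion.] \emph{Mark} each live row $j$ independently with probability
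$1-\prod_{i\in F}s_{ij}$. Delete the marked rows in order, skipping any that have
ceased to be live.
\end{description}
After balancing, live rows have $s_{jj}=0$, so a row that fires is marked. Some row
fires whenever $\lambda\le R/2$. Hence there are at most $4n$ firing steps on average,
and at most $nN$ halvings.

\subsection{Relation to M-estimation}

At each balanced state of batch deletion we record a \emph{rounded fit}, computed on
a copy of the weights. Go through the rows with $0<\omega_j<1$ in order. Delete row
$j$ with probability $(1-\omega_j)P_{jj}$, and otherwise reset $\omega_j$ to $1$,
updating $P$ each time. Then fit ordinary least squares to the remaining rows. The
output of the algorithm is the list $\Theta$ of these fits.

\begin{lemma}\label{le:round}
Consider a balanced state reached after $M$ marks in total. Conditionally on the data
and the history, its rounded fit $\theta$ satisfies, for every $\sigma>0$,
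\[
\E\,\cL_\sigma(\theta)\le5\gamma n+M+Q/\sigma^2 .
\]
\end{lemma}
The proof is in Appendix \ref{app:weights}.

\subsection{Contrast to convex M-estimation}

\begin{propo}\label{pr:convex}
Let $\delta\ge2$ be an integer and $n=\delta p$. There is a design in general position
with the following property. For any strictly increasing convex functions
$\rho_1,\dots,\rho_n$ on $[0,\infty)$, there is a set $S$ of $\delta$ rows such that
$\theta_0$ fails to minimize $\sum_i\rho_i(|Y_i-X_i\theta|)$ whenever $|W_i-2e_1|\le1$
on $S$ and $W_i=0$ elsewhere.
\end{propo}

\begin{proof}
Split the rows into $p$ groups of size $\delta$, and give group $g$ the covariate
$e_g$. Perturb the entries by at most $1/(10n)$ to reach general position. Let $S$ be
a group, say $g$, containing a row with the largest $\rho_i'(0+)$. Put
$b=\sum_{i\in S}\rho_i'(|W_i|-)$, so that $b>0$ and $b\ge\max_i\rho_i'(0+)$. On $S$ we
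have $\<W_i,e_1\>\ge|W_i|/3$. The derivative of the objective at $\theta_0$ in the
direction $e_ge_1^\sT$ is therefore at most $-0.3\,b+0.1\,b<0$.
\end{proof}

\section{Survival description of random deletion}

\subsection{Continuous time}

For the analysis we run the algorithms in continuous time, with instantaneous
balancing. In single deletion, row $i$ is deleted at rate $|r_i|^2$. In batch
deletion, firing steps occur at the points $(t,\lambda)$ of a Poisson process of
intensity $2\lambda\,\de\lambda\,\de t$. Points with $\lambda>R$ have no effect, and
row $i$ fires at a rate between $|r_i|^2/4$ and $|r_i|^2$.

In both cases the sequence of states has the same law as before. Given the data, it is
a Markov chain on a finite set.

\subsection{The clock of one observation}

Fix a row $j$ and all the other errors, and write $x=W_j$. At a state where $j$ is
live, $r$ is an affine function of $x$:
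\begin{equation}\label{eq:affine}
r_i=r_i^0+\sqrt{\omega_j}\,P_{ij}(x-c),\qquad r_j^0=0 .
\end{equation}
Here $c\in\R^q$ is the error of the leave-one-out prediction at $X_j$. Both $c$ and
$r^0$ are functions of the state and of the other errors. They depend on $x$ only
through the past deletions.

\begin{definition}
The \emph{clock} of row $j$ is $\tau(t)=\int_0^t\omega_jP_{jj}\,\de t'$, stopped if the
algorithm reports failure. For a given law of $x$, the \emph{survival function} is
$S(s)=\prob(\tau(\infty)>s)$.
\end{definition}
The clock runs only while $j$ is live, and $\tau(t)\le t$. By \eqref{eq:affine},
\begin{equation}\label{eq:clock}
\sqrt{\omega_j}\,r_j\,\de t=(x-c)\,\de\tau,\qquad
|r_j|^2\,\de t=P_{jj}|x-c|^2\,\de\tau .
\end{equation}

\subsection{Survival bounds}

If the path of $c$ were independent of $x$, survival up to $s$ would confine $x$ to a
ball of radius about $s^{-1/2}$, and $S(s)$ would be $O(s^{-q/2})$. The next two
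theorems show that enough of this decay remains. Both hold for all values of the other
errors. They are proved in Appendix \ref{app:survival}.

\begin{thm}\label{th:survB}
Consider batch deletion, and let $x$ be uniform on $\{|x|\le b\}$. Then
\[
S(s)\le(s_0/s)^{\kappa},\qquad s_0=\frac{8a}{\gamma b^2},\qquad
\kappa=\frac{\min(q,2)}2\,(1-\alpha).
\]
\end{thm}

\begin{thm}\label{th:survS}
There is $h_q>0$, depending only on $q\ge2$, such that single deletion with $h\le h_q$
and $x\sim\normal(0,I_q)$ satisfies $S(s)\le(3/s)^{3/4}$.
\end{thm}

\section{Guarantees for every design}

Call a finite measure on $\R^q$ \emph{radial} if it is the sum of an atom at $0$ and a
measure whose density is a nonincreasing function of $|z|$. Equivalently, it is a
mixture of an atom at $0$ and uniform laws on centered balls.

\begin{definition}
Radial measures $\nu_1,\dots,\nu_n$ form an \emph{envelope} for $W$ if, for each $i$,
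the conditional law of $W_i$ given the other errors is almost surely at most $\nu_i$.
\end{definition}

The envelope is not known to the algorithm. For independent errors with radial laws,
it can be the laws themselves. For $q=1$, a unimodal law with mode $0$ has an envelope
of mass $2$. The law $\normal(m,s^2I_q)$ has an envelope with density
$(2\pi s^2)^{-q/2}\exp\{-(|z|-|m|)_+^2/2s^2\}$, whose mass is at most
$C_q(1+|m|/s)^q$. This covers adversarial values perturbed by a fixed relative amount.

The main theorem also allows a deterministic disturbance $V$, which can represent
arbitrary inlier noise or misspecification.

\begin{thm}[Approximation of the truncated loss]\label{th:main}
Let $Y=\bX\theta_0+V+W$, where $\bX$ is any matrix of rank $p$, $V$ is deterministic,
and $W$ has envelope $(\nu_i)$. Let $\eps\in(0,1)$ and $\alpha\in(0,1/4]$. Batch
deletion with $\gamma=\eps/5$ runs in polynomial time, and for every $\sigma>0$,
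\begin{equation}\label{eq:main}
\E\min_{\theta\in\Theta}\cL_\sigma(\theta)\le\eps n+\frac{C}{\eps^5\alpha^{10}}
\Big\{\frac{\|V\|^2}{\sigma^2}+\sum_{i=1}^n\int\varphi\big(|z|/\sigma\big)\,\nu_i(\de z)\Big\}.
\end{equation}
Here $C$ is an absolute constant, and
\[
\varphi(t)=\min\{t^2,1\}\quad\text{if }q\ge2,\qquad
\varphi(t)=\min\{t^2,t^\alpha,n^{2\alpha}\}\quad\text{if }q=1 .
\]
\end{thm}
The proof is in Appendix \ref{app:main}. Choosing the best member of $\Theta$ gives
\eqref{eq:headline}.

\begin{coro}[Exact recovery]\label{co:exact}
Let $\bX$ be in general position, with $\delta>1$ and $V=0$. Put
$k=\sum_i\nu_i(\R^q\setminus\{0\})$. For $q\ge2$ and $\eta\in(0,1)$, there is a
polynomial time estimator with $\prob(\htheta\ne\theta_0)\le\eta$ whenever
\[
k\le c\,\eta^6(1-1/\delta)^6\,n,
\]
where $c>0$ is absolute. For $q=1$ the same holds with $n/(\log n)^{10}$ in place
of $n$.
\end{coro}

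\begin{proof}
Let $\htheta$ minimize $\cL_0$ over $\Theta$, and take $\alpha=1/4$. Letting
$\sigma\downarrow0$ in \eqref{eq:main} gives
$\E\cL_0(\htheta)\le\eps n+C\eps^{-5}k$. Also $\E\cL_0(\theta_0)\le k$. If
$\htheta\ne\theta_0$, general position forces
$\cL_0(\htheta)+\cL_0(\theta_0)>n-p$. Apply Markov's inequality with
$\eps=\eta(1-1/\delta)/2$. For $q=1$, take $\alpha=1/(4+\log n)$, so that
$n^{2\alpha}\le e^2$.
\end{proof}

\begin{coro}[Heavy tails]\label{co:tails}
Let $V=0$, and let the errors be i.i.d.\ with a law bounded by a radial measure $\nu$.
If $q=1$, assume $\int|z|^\alpha\nu(\de z)<\infty$ for some $\alpha>0$. For each
$\eps>0$ there is $R=R(\eps,\nu)$ such that the following holds for all $n$, $p$ and
$\bX$.
\begin{enumerate}
\item[(a)] A polynomial time estimator satisfies
$\E\,\#\{i:|X_i(\htheta-\theta_0)|>R\}\le\eps n$.
\item[(b)] If $q=1$ and the errors are symmetric, polynomial time fitted values
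$\widehat\mu_i$ satisfy
\[
\E\,\#\big\{i:|\widehat\mu_i-X_i\theta_0|>R\sqrt{p/n}\big\}\le\eps n .
\]
\end{enumerate}
\end{coro}

The scale $\sqrt{p/n}$ is that of least squares under Gaussian noise. The vector
$\widehat\mu$ need not lie in the column space of $\bX$.

\begin{proof}
It suffices to prove both bounds with $C\eps$ in place of $\eps$.

(a) By dominated convergence, we can choose $\sigma=\sigma(\eps,\nu)$ so that the right
side of \eqref{eq:main} is at most $2\eps n$ and $\prob(|W_1|>\sigma)\le\eps$. Let
$\htheta$ be the first minimizer of $\cL_\sigma$ in $\Theta$. If
$|X_i(\htheta-\theta_0)|>2\sigma$, then the residual or the error of row $i$ exceeds
$\sigma$. So $R=2\sigma$ works.

(b) Let $m=\lceil p/\eps^2\rceil$ and $L=\lfloor n/m\rfloor$. If $L<16/\eps$, then
$n/p$ is bounded and (a) applies. Otherwise draw $L$ disjoint random groups of $m$
rows. Apply (a) to each group, using a basis of its columns, to get
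$\htheta_1,\dots,\htheta_L$.

The prediction $X_i\htheta_\ell$ is well defined when $X_i$ is in the row space of
group $\ell$. By exchangeability, this fails for an expected fraction at most $p/m$ of
the rows. Call $(i,\ell)$ good if the prediction is defined and
$e_{i\ell}=X_i(\htheta_\ell-\theta_0)$ has $|e_{i\ell}|\le R$. The sets
$\{i:|X_i\theta|>R\}$ have VC dimension $O(p)$. Their frequencies in a random group
and in the whole design thus differ uniformly by $O(\sqrt{p/m})$ in expectation.
Hence the expected fraction of bad pairs is $O(\eps)$. So is the expected fraction of
rows with fewer than $L/2$ good pairs.

Let $\psi$ be clipping to $[-2R,2R]$. Let $\widehat\mu_i$ be a zero of the
nonincreasing function $f_i(t)=\sum_\ell\psi(X_i\htheta_\ell-t)$, where the sum is over
the defined predictions. Given the groups, the $e_{i\ell}$ are independent in $\ell$.
They are symmetric, because the algorithm is equivariant under shifts of $\theta_0$
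and under $Y\mapsto-Y$. By Chebyshev's inequality,
$|f_i(X_i\theta_0)|<2R\sqrt{L/\eps}$ with probability at least $1-\eps$. If row $i$ has
$L/2$ good pairs, $f_i$ has slope at most $-L/2$ within distance $R$ of $X_i\theta_0$.
When both events hold, $|\widehat\mu_i-X_i\theta_0|\le4R/\sqrt{\eps L}$.
\end{proof}

For large $\delta$, the simpler algorithm tolerates a majority of outliers.

\begin{thm}[Recovery from a small fraction of inliers]\label{th:most}
Let $q\ge2$, and let $\bX$ be in general position. In model \eqref{eq:model}, let
$W_i\sim\normal(0,\sigma_i^2I_q)$ be independent, where the $\sigma_i\ge0$ are
arbitrary and at least $\beta n$ of them vanish. If $\beta\delta\ge12$, single deletion
with $h=6/(\beta\delta)$ outputs $\theta_0$ with probability at least
\[
1-C_q\,(\beta^8\delta)^{-1/7}.
\]
\end{thm}
The proof is in Appendix \ref{app:most}. By conditioning on the scales, the theorem
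covers Gaussian scale mixtures such as the multivariate Cauchy law.

\section{Discussion}

Unlike \cite{DM16}, we give bounds and no exact variance formula. The constants of
batch deletion are very large, and we make no claim that it is practical as stated.
Three questions remain open.
\begin{enumerate}
\item Can a constant fraction of outliers of unbounded size be corrected when $q=1$?
The sum in Section \ref{sec:heuristic} diverges in this case, so a new idea is needed.
\item Does the failure probability in Corollary \ref{co:exact} tend to zero at a fixed
fraction of outliers? Our proof controls only an expectation.
\item How many inliers does Theorem \ref{th:most} really need? We have not optimized
the exponent $1/8$.
\end{enumerate}

\section{Duality between robust regression and sparse recovery}

Robust regression is dual to sparse recovery from underdetermined equations
\cite[Section 6]{DM16}. Let $A\in\R^{m\times n}$, $m<n$, have any $m$ columns linearly
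independent, and suppose we observe $AW$. Let the columns of $\bX$ be a basis of the
null space of $A$, and let $Y$ be any solution of $AY=AW$. Then \eqref{eq:model} holds
with $p=n-m$, and $\bX$ is in general position. Corollary \ref{co:exact} gives the
following.

\begin{coro}
Let $W\in\R^{n\times2}$ have at most $k$ nonzero rows, at arbitrary positions, and let
these rows be independent with radial laws. If $k\le c\,(m/n)^6n$, then $W$ can be
recovered from $AW$ in polynomial time with probability $0.99$.
\end{coro}

Thus, at any fixed undersampling ratio, every matrix in general position allows
efficient recovery at linear sparsity. The proof of Theorem \ref{th:main} applies
unchanged to complex matrices and one complex response, with squares replaced by
squared moduli and $\mathbb C$ identified with $\R^2$. The corollary therefore also
holds for a single sparse vector in $\mathbb C^n$.

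\appendix

\section{Properties of the weights}\label{app:weights}

By \eqref{eq:lev}, halving $\omega_j$ at most doubles $P_{jj}$ and at most halves the
leverage $1-P_{jj}$. Lowering any other weight can only lower $P_{jj}$.

\subsection{Balancing in single deletion}

A row with $0<\omega_j<1$ has leverage at least $h/2$. The leverages sum to $p$, so
there are at most $2p/h$ such rows. While $3p/h$ rows remain, some set $I$ of $p$ rows
therefore has weight one. By Cramer's rule and the Cauchy--Binet formula, the leverage
of row $j$ is at most
\[
\omega_jX_j(\bX_I^\sT\bX_I)^{-1}X_j^\sT\le\omega_j\Delta .
\]
Hence only weights above $h/\Delta$ are halved.

\subsection{Proof of Lemma \ref{le:round}}

We first count the deletions made during balancing. With $A=\{i:\omega_i>0\}$, let
\[
D=\frac{\det(\bX^\sT\Omega\bX)}{\prod_{i\in A}\omega_i}
=\sum_{I\subseteq A,\,|I|=p}\det(\bX_I)^2\prod_{i\in A\setminus I}\omega_i^{-1}.
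\]
This is always at least $1/\Delta$ times its initial value. A halving multiplies $D$
by $1+P_{jj}\le e^\gamma$. A deletion multiplies it by $\omega_jP_{jj}\le1$, and this
factor is at most $2^{-N}$ for a deletion during balancing. If there are $f$ of the
latter, then $2^{-Nf}e^{\gamma nN}\ge1/\Delta$. So $f\le3\gamma n$.

Next consider rounding. Let $K=\Omega^{1/2}P\Omega^{1/2}$, so that
$Q={\rm tr}(Y^\sT KY)$ and $K_{jj}=\omega_jP_{jj}$. As a function of one weight, the
rank-one update formula gives
\[
K(\omega_j)=K(0)+\frac{\omega_j}{1+\omega_jg_j}\,K',
\]
where $K'$ does not depend on $\omega_j$. It follows that
\[
K(\omega_j)=\pi_jK(0)+(1-\pi_j)K(1),\qquad \pi_j=(1-\omega_j)P_{jj}.
\]
If $g_j=\infty$, then $\pi_j=0$ and resetting $\omega_j$ leaves $K$ unchanged. So $K$
is a martingale during rounding, and the final residual sum of squares has
expectation $Q$.

Moreover $\pi_j=(1/\omega_j-1)K_{jj}$ is linear in $K$. The probability that rounding
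deletes $j$ is therefore the initial value of $\pi_j$. This is at most $2\gamma$,
because a row that has been halved has $P_{jj}\le2\gamma$. Each deleted row adds at
most $1$ to $\cL_\sigma$, which proves the lemma.\qed

\section{Proof of the survival bounds (Theorems \ref{th:survB} and \ref{th:survS})}
\label{app:survival}

Write $\prob_x$ for the law of the process given $W_j=x$. In each proof we compare it
with a process $\G$ that does not depend on $x$.

\subsection{The information revealed by one other row}

For $u,\bar u,s\in[0,1]$, put
\[
f(u,\bar u;s)=(su)^a\,\bar u^{1-a}+(1-u)^a(1-\bar u)^{1-a},
\]
where a term whose first factor vanishes is zero.

\begin{lemma}\label{le:site}
Let $0<Bt^2<1$ with $t>0$, and put $\xi=2t/\gamma$. For every $z_0\ge0$ there is
$\bar u\in(0,1)$ such that
\[
f\big(\chi(z),\bar u;1-Bt^2\big)\le1+t^2/144\qquad\text{whenever }z\ge0,\ |z-z_0|\le\xi .
\]
\end{lemma}

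\begin{proof}
Note that $\xi\le2\cdot10^{-6}\gamma a^{-4}$. Put $u=\chi(z)$, $u_0=\chi(z_0)$,
$y_0=y(z_0)$, $v=u_0(1-u_0)$, and
\[
d=\pi\xi(y_0+\xi),\qquad M=1+2a^2d^2\le1+1/a,\qquad \bar u=(u_0+a^2d^2)/M .
\]
The arguments of the sine in $u$ and $u_0$ differ by at most $d$. So
$|u-u_0|\le2d\sqrt v+d^2$, and
\begin{equation}\label{eq:ubar}
|u-\bar u|\le2d\sqrt v+2a^2d^2,\qquad \bar u(1-\bar u)\ge(v+a^2d^2)/M^2 .
\end{equation}
It follows that $(u-\bar u)^2\le13a^2d^2\,\bar u(1-\bar u)$.

Since $2d\sqrt{u_0}\le(u_0+a^2d^2)/a$, we have $u/\bar u\le(1+1/a)^2$. The same bound
holds for $(1-u)/(1-\bar u)$. For $0\le L\le(1+1/a)^2$, Taylor's formula gives
$L^a\le1+a(L-1)+\frac{e^2}2a^2(L-1)^2$. Therefore
\begin{equation}\label{eq:excess}
f(u,\bar u;1)\le1+50a^4d^2 .
\end{equation}

Let $y_*=\gamma/(2000a^2)$, so that $\xi\le y_*/(250a^2)$. If $y_0\le y_*$, then
$d\le2\pi\xi y_*$ and $50a^4d^2\le800\pi^2t^2/2000^2\le t^2/144$. This proves the
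claim, since $f$ increases with $s$.

If $y_0>y_*$, then $d\le2\pi\xi y_0$. Since $u_0\ge y_0^4$, we get
$d\le\sqrt{u_0}/(10a^2)$. By \eqref{eq:ubar}, $|u-\bar u|\le u_0/(2a)\le\bar u/a$.
Hence $u^a\bar u^{1-a}\ge\bar u/4\ge y_0^4/8$. Changing $s$ from $1$ to $1-Bt^2$ thus
lowers $f$ by at least $Bt^2y_0^4/8$. The excess in \eqref{eq:excess} is at most
$800\pi^2a^4\gamma^{-2}t^2y_0^2$. This is smaller, because
$By_*^2/8=31250\,a^4\gamma^{-2}$. So $f\le1$ in this case.
\end{proof}

\subsection{Proof of Theorem \ref{th:survB}}

Consider a balanced state where $j$ is live, and a level $\lambda$. Let
$J=\{i:0<BP_{ij}^2<1\}$, $z_i=|r_i^0|/\lambda$, and
\[
\mu(\lambda)=\sum_{i\in J}P_{ij}^2\,\one\{|r_i^0|\ge\lambda\}\le1 .
\]
Under $\G$, row $i$ fires with the following probability $\bar u_i$.
\begin{itemize}
\item If $P_{ij}=0$, then $\bar u_i=\chi(z_i)$.
\item If $BP_{ij}^2\ge1$, which includes $i=j$, then $\bar u_i=0$.
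\item If $i\in J$, then $\bar u_i=0$ for $z_i<1/2$ and $\bar u_i=1$ for $z_i\ge3$.
Otherwise $\bar u_i$ is given by Lemma \ref{le:site}, with $t=|P_{ij}|$ and $z_0=z_i$.
\end{itemize}
Row $j$ is never marked under $\G$. All other rules are unchanged, except that we
ignore the stopping rule $Q=0$, which has no effect under $\prob_x$. We stop when $j$
ceases to be live. Since $|x|\le b$ and there are finitely many states, all levels
above some constant have no effect under either law, and we discard them.

\emph{One firing step.} Let $u_i=\chi(|r_i|/\lambda)$. Restrict the law of one step
under $\prob_x$ to the event that $j$ is not marked. If $\lambda\le|r_j|/2$, then $j$
fires and this measure is zero. Otherwise \eqref{eq:affine} gives
\[
|r_i-r_i^0|/\lambda\le2|P_{ij}|/\gamma,
\]
which is less than $1/2$ for $i\in J$. So $u_i=\bar u_i$ whenever $i\in J$ and
$z_i\notin[1/2,3)$. The restricted law therefore has a density with respect to the
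step under $\G$. By independence, the $a$-th moment of this density is
\[
Z(\lambda)=\prod_if(u_i,\bar u_i;s_{ij}).
\]
The factors with $i\in J$ and $1/2\le z_i<3$ are at most $1+P_{ij}^2/144$. Those with
$i\in J$ and $z_i\ge3$ equal $s_{ij}^a\le1-P_{ij}^2$. All others are at most $1$.
Hence
\[
Z(\lambda)\le\one\{\lambda>|r_j|/2\}\,\exp\{\mu(\lambda/2)/144-\mu(3\lambda)\},
\]
and so
\[
Z(\lambda)-1\le\tfrac1{72}\mu(\lambda/2)-\tfrac12\mu(3\lambda)
-\tfrac12\one\{\lambda\le|r_j|/2\}.
\]
The integral $\int_0^\infty\mu(k\lambda)\,2\lambda\,\de\lambda$ is proportional to
$k^{-2}$. The first two terms therefore cancel on integration, and
\begin{equation}\label{eq:drift}
\int_0^\infty(Z(\lambda)-1)\,2\lambda\,\de\lambda\le-|r_j|^2/8 .
\end{equation}

\emph{The whole path.} Let $L_t$ be the product of these densities up to time $t$, and
let $A_t=\frac18\int_0^t|r_j|^2\de t'$. By \eqref{eq:drift}, $L_t^ae^{A_t}$ is a
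supermartingale under $\G$. Let $T_s$ be the time at which the clock passes $s$, and
$E=\{T_s<\infty\}$. Optional stopping and H\"older's inequality give
\[
\prob_x(E)=\E_\G[L_{T_s};E]\le\big(\E_\G[e^{-A_{T_s}/(a-1)};E]\big)^{1-\alpha}.
\]
On $E$, let $\bar c=s^{-1}\int_0^sc\,\de\tau$. By \eqref{eq:clock} and Jensen's
inequality, $A_{T_s}\ge\gamma s|x-\bar c|^2/8$. Under $\G$, the law of $(\one_E,\bar c)$
does not depend on $x$.

Put $d=\min(q,2)$. For $x$ uniform on the ball and any fixed $\bar c$, we have
$\prob(|x-\bar c|\le t)\le(t/b)^d$. Hence $\E e^{-k|x-\bar c|^2}\le(kb^2)^{-d/2}$ for
$k>0$. Take $k=\gamma s/(8a)$, average over $x$, and use the concavity of
$t^{1-\alpha}$.\qed

\subsection{Proof of Theorem \ref{th:survS}}

We dominate the unnormalized posterior of $x$ by a multiple of an isotropic Gaussian
density. Along a history we update a law $\normal(\mu,vI_q)$, starting from
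$\normal(0,I_q)$, and write $\<\cdot\>$ for its expectation.

Between deletions, tilt this law by $e^{-Q(x)\de t}$. By \eqref{eq:affine}, it stays
isotropic Gaussian, with $\de(1/v)=2\,\de\tau$.

For $i\ne j$, write $r_i=\bar r+gZ$, where $Z=(x-\mu)/\sqrt v$ and
$g^2=\omega_jP_{ij}^2v$. With $A=|\bar r|^2+4qg^2$, put
\[
U=|r_i|^2/A-1,\qquad \ell_i(x)=Ae^U\ge|r_i|^2,
\]
and put $\ell_i=0$ if $A=0$. When row $i$ is deleted, tilt the law by $\ell_i$. Since
$g^2/A\le1/8$, it remains an isotropic Gaussian, and $1/v$ does not increase. We have
\[
|U|\le\frac{|g|}{\sqrt A}\,(2|Z|+|Z|^2+4q),\qquad U\le|Z|+|Z|^2/8 .
\]
The inequality $e^U\le1+U+U^2e^{U_+}$ then gives
\begin{equation}\label{eq:ell}
\<\ell_i\>\le\<|r_i|^2\>+C_q\,\omega_jP_{ij}^2v .
\end{equation}

Under $\G$, delete each row $i\ne j$ at rate $\<\ell_i\>$, and never delete $j$. Under
$\prob_x$, the density of a history is the product of the squared residuals of the
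deleted rows, times $\exp(-\int Q\,\de t)$. Replace each squared residual by $\ell_i$
and integrate over $x$. On histories where $j$ survives, the resulting density with
respect to $\G$ is
\[
m_t=\exp\int_0^t\Big(\sum_{i\ne j}\<\ell_i\>-\<Q\>\Big)\de t' .
\]
Now $\sum_{i\ne j}P_{ij}^2\le hP_{jj}$, and $\<|x-c|^2\>\ge qv\ge2v$. By
\eqref{eq:clock} and \eqref{eq:ell}, between deletions,
\[
\frac{\de}{\de\tau}\log\Big\{m\Big(\frac1v+\frac\tau3\Big)^{3/4}\Big\}
\le v\Big(C_qh-2(1-h)+\frac74\Big).
\]
This is negative for small $h$. The quantity in braces starts at $1$ and does not
increase at deletions. So $m\le(3/s)^{3/4}$ when the clock passes $s$. Taking the
expectation under $\G$ proves the theorem.\qed

\section{Proof of the approximation guarantee (Theorem \ref{th:main})}\label{app:main}

The term $V$ only changes $c$ and $r^0$ in \eqref{eq:affine}, so Theorem
\ref{th:survB} still applies. Let $T=1/\sigma^2$.

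A firing set $F$ produces at most $B\sum_{i\in F}\sum_jP_{ij}^2\le B|F|$ marks on
average. So marks occur at rate at most $BQ$. Since $Q$ is nonincreasing,
$Q(T)/\sigma^2\le\int_0^TQ\,\de t$. Lemma \ref{le:round}, applied to the state at time
$T$, gives
\begin{equation}\label{eq:reduce}
\E\min_\Theta\cL_\sigma\le\eps n+(B+1)\,\E\int_0^TQ\,\de t .
\end{equation}

Let $W'$ be $W$ with the rows of norm above $\sigma$ set to zero. Since
$Q=\sum_j\sqrt{\omega_j}\<V_j+W_j,r_j\>$ and $\omega_j\le1$,
\[
Q\le\sqrt Q\,\|V+W'\|+\sum_{j:|W_j|>\sigma}\sqrt{\omega_j}\,|W_j||r_j| .
\]
It follows that
\begin{equation}\label{eq:split}
Q\le\|V+W'\|^2+2\sum_{j:|W_j|>\sigma}\min\{\sqrt{\omega_j}\,|W_j||r_j|,\ Q\}.
\end{equation}
The minimum can be inserted because the inequality is trivial if any term reaches $Q$.
The first term of \eqref{eq:split} contributes at most twice the expression in braces
in \eqref{eq:main} to $\E\int_0^TQ\,\de t$.

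Fix $j$ and the other errors, and define
\[
G(x)=\one\{|x|>\sigma\}\ \E_x\int_0^T\min\{\sqrt{\omega_j}\,|x||r_j|,\ Q\}\,\de t .
\]
We claim that, for $x$ uniform on any centered ball,
\begin{equation}\label{eq:claim}
\E\,G(x)\le Ca^{3/2}\gamma^{-1}\,\E\,\varphi(|x|/\sigma).
\end{equation}
The conditional law of $W_j$ is bounded by $\nu_j$, which is a mixture of such laws and
an atom at $0$. So \eqref{eq:claim} bounds $\E G(W_j)$ by
$Ca^{3/2}\gamma^{-1}\int\varphi(|z|/\sigma)\nu_j(\de z)$. Together with
\eqref{eq:reduce} and \eqref{eq:split}, this proves the theorem.

To prove \eqref{eq:claim}, let $b$ be the radius. We may assume $b>\sigma$. Row $j$
fires at most once, and at rate at least $|r_j|^2/4$. By \eqref{eq:clock},
\[
\E\int_{\tau>s}|x-c|^2\,\de\tau\le4S(s)/\gamma .
\]
The Cauchy--Schwarz inequality then gives
\[
\E\int_{s<\tau\le2s}|x-c|\,\de\tau\le2\sqrt{s/\gamma}\;S(s),\qquad
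\E\int_{\tau\le s_0}|x-c|\,\de\tau\le2\sqrt{s_0/\gamma}.
\]

Let $K\ge0$ be the least integer with $2^K\ge\min\{T/s_0,n^4\}$. If $2^Ks_0\ge T$, the
clock cannot pass $2^Ks_0$ before time $T$. Otherwise it does so with probability at
most $n^{-4\kappa}\le1/n$, by Theorem \ref{th:survB}. From any state, the expected
remaining value of $\int Q\,\de t$ is at most $4n$, since at most $n$ rows fire. So the
period after the clock passes $2^Ks_0$ contributes at most $4$. Summing over the
earlier dyadic intervals gives
\[
\E\,G(x)\le4+2b\sqrt{s_0/\gamma}\,\Big(1+\sum_{0\le k<K}2^{k(1/2-\kappa)}\Big),
\qquad b\sqrt{s_0/\gamma}=\sqrt{8a}/\gamma .
\]
If $q\ge2$, then $\kappa\ge3/4$ and the sum is bounded. If $q=1$, then
$1/2-\kappa=\alpha/2$ and the sum is at most $4a\min\{b/\sigma,n^2\}^\alpha$. In both
cases $\E G(x)\le Ca^{3/2}\gamma^{-1}\varphi(b/\sigma)$.

Finally, $|x|\ge b/2$ with probability at least $1/2$, and
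$\varphi(t/2)\ge\varphi(t)/4$. So $\varphi(b/\sigma)\le8\,\E\varphi(|x|/\sigma)$, and
\eqref{eq:claim} follows.\qed

\section{Proof of recovery from few inliers (Theorem \ref{th:most})}\label{app:most}

We may assume $h\le h_q$, since otherwise the bound is trivial for large $C_q$. Let $D$
be the number of inliers deleted. Note that $3p/h=\beta n/2$. If $D\le\beta n/2$, the
algorithm never reports failure. It then stops with $Q=0$ and at least $p$ inliers
left, so it outputs $\theta_0$. By Markov's inequality it suffices to show that
$\E D\le C_qh^{1/7}n$.

Rows are deleted at total rate $Q=\sum_j\sqrt{\omega_j}\<W_j,r_j\>$. Subtract the
rates of the outliers and use \eqref{eq:clock}. This expresses $\E D$ as the sum, over
the outliers $j$, of
\begin{equation}\label{eq:false}
\E\int\<c,x-c\>\,\de\tau+\E\int(1-P_{jj})|x-c|^2\,\de\tau .
\end{equation}
The bounds below show that these integrals converge absolutely. Fix $j$ and the other
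errors. Rescaling all errors only changes the speed of the process and leaves
\eqref{eq:false} unchanged, so we take $x\sim\normal(0,I_q)$.

Let $A=\int|x-c|^2\de\tau$. The cumulative hazard of row $j$ is at least $A/2$. Given
$x$, the variable $A/2$ is therefore stochastically smaller than a standard
exponential. In particular, the second term of \eqref{eq:false} is at most $2h$. We
split the first term at clock time $s\ge1$.

\emph{Late times.} We have $\<c,x-c\>\le|x||x-c|$. H\"older's inequality gives
$\E[|x|^2;\tau(\infty)>t]\le C_qS(t)^{9/10}$. Also
$\E\int_{\tau>t}|x-c|^2\de\tau\le2S(t)$. By Cauchy--Schwarz and Theorem
\ref{th:survS},
\[
\E\int_{\tau>s}|x||x-c|\,\de\tau
\le C_q\sum_{k\ge0}(2^ks)^{1/2}S(2^ks)^{19/20}\le C_qs^{-1/5}.
\]

\emph{Early times.} Let $\Phi=\int_{\tau\le s}\<c,x-c\>\,\de\tau$. Define a law
$\prob'$ under which $x\sim\normal(0,I_q)$, each row $i\ne j$ is deleted at rate
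$|r_i^0|^2$, and row $j$ is deleted at rate $|x-c|^2$ per unit of clock time. Stop both
processes when $j$ is deleted, on failure, or when $\tau=s$. The exponential bound on
$A$ holds under both laws, and $|\Phi|\le|x|\sqrt{sA}+A$. So $\Phi$ has second moment
at most $C_qs$ under both.

By \eqref{eq:affine}, the squared differences of the square roots of the rates sum to
at most $2h|x-c|^2$ per unit of clock time. The Hellinger affinity of two jump
processes decreases at half this sum, integrated against the geometric mean of the two
laws. Bounding the geometric mean by the arithmetic mean gives
\[
\int\big(\sqrt{\de\prob}-\sqrt{\de\prob'}\big)^2\le h\,(\E A+\E'A)\le4h .
\]
By Cauchy--Schwarz, $|\E\Phi-\E'\Phi|\le C_q\sqrt{sh}$.

It remains to show that $\E'\Phi\le0$. Under $\prob'$, the deletions of the other rows,
and so the path of $c$, can be generated independently of $x$. Given this path, the
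law of $x$ restricted to survival up to clock time $\tau$ is $m\,\normal(\mu,vI_q)$.
With $\zeta=\mu-c$ and dots denoting derivatives in $\tau$,
\[
\dot m=-m(qv+|\zeta|^2),\qquad \dot\mu=-2v\zeta,\qquad \frac{\de}{\de\tau}\frac1v=2 .
\]
Because $q\ge2$,
\[
\frac{\de}{\de\tau}\,\frac{m|\mu|^2}{4v}
=-m\Big\{\frac{q-2}4|\mu|^2+\frac{|\zeta|^2|\mu|^2}{4v}+\<\mu,\zeta\>\Big\}
\le-m\<\mu,\zeta\>\le-m\<c,\zeta\>.
\]
The function $m|\mu|^2/(4v)$ is nonnegative and starts at zero. So
$\int_{\tau\le s}m\<c,\zeta\>\,\de\tau\le0$, and this integral is the conditional
expectation of $\Phi$.

Altogether, \eqref{eq:false} is at most $2h+C_q(s^{-1/5}+\sqrt{sh})$. Taking
$s=h^{-5/7}$ completes the proof.\qed

\end{document}
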